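\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}[lem]{Definition}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem*{nb}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}

\title{\textbf{A short construction of degenerate blow-up profiles\\ for the semilinear heat equation}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Merle and Zaag constructed a solution of the semilinear heat equation in the plane which blows up at a single point with a cross-shaped profile. We give a short proof of their theorem and remove its largeness condition on the parameter of the profile. The proof consists of an explicit approximation of $u^{1-p}$ and one contraction in a weighted supremum norm. It works in every dimension and for every nonnegative form of even degree at least four.
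\end{abstract}

\section{Introduction}

This paper is concerned with positive solutions of
\begin{equation}\label{equ}
\partial_t u=\Delta u+|u|^{p-1}u,\qquad (x,t)\in\R^N\times[0,T),\quad p>1,
\end{equation}
which blow up at time $T$ at the origin. Their local behavior is usually described in the similarity variables of Giga and Kohn \cite{GK85},
\begin{equation}\label{defw}
w(y,s)=(T-t)^{\frac1{p-1}}u(x,t),\qquad y=\frac{x}{\sqrt{T-t}},\quad s=-\log(T-t).
\end{equation}
When $(N-2)p<N+2$, the function $w$ tends to $\kappa=(p-1)^{-\frac1{p-1}}$ on compact sets \cite{GK89}. The next term was classified by Filippas and Kohn \cite{FK}, Filippas and Liu \cite{FL} and Vel\'azquez \cite{V}. Unless $w\equiv\kappa$, either it has size $1/s$, or
\begin{equation}\label{Am}
w(y,s)-\kappa\sim-e^{-(\frac m2-1)s}\,(e^{-\Delta}B)(y)\quad\mbox{as }s\to\infty,
\end{equation}
where $B\not\equiv0$ is a nonnegative form of even degree $m\ge4$. Here and below, for a polynomial $F$,
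\[
e^{-\tau\Delta}F=\sum_{j\ge0}\frac{(-\tau)^j}{j!}\Delta^jF,
\]
which is a finite sum. Thus $e^{-\Delta}$ replaces each power $y_i^n$ by the rescaled Hermite polynomial $h_n(y_i)$; for instance $h_2(\xi)=\xi^2-2$. The profile \eqref{Am} is called \emph{degenerate} if $B$ vanishes at some point other than the origin.

\subsection{Known constructions and the obstacle in the degenerate case}

In one dimension, solutions obeying \eqref{Am} were obtained by Herrero and Vel\'azquez \cite{HV} for $m=4$ and by Bricmont and Kupiainen \cite{BK} for all even $m\ge4$. Duong, Nouaili and Zaag \cite{DNZ} later gave a proof by modulation. For unstable patterns in higher dimensions, see Amadori \cite{A}.

A degenerate form does not determine the blow-up set. For $B=y_1^2y_2^2$, the natural approximate solution blows up on both axes, and terms of degree six are needed to isolate the origin. Merle and Zaag \cite{MZ} overcame this difficulty. They control the Hermite components of $w$ in a shrinking set and select the initial data by a degree argument, as in \cite{BK,MZ97}. The required $L^\infty$ bound comes from a Liouville theorem and from a study of the similarity variables centered at every point, in three separate regions. Duan \cite{D} adapted this scheme to blow-up on a sphere.

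\subsection{Main result}

We prove the following statement. For large $\delta$, it contains Theorem 1 of \cite{MZ}.

\begin{thm}[Single-point blow-up with a cross-shaped profile]\label{th1}
Let $N=2$, $p>1$ and $\delta>0$. There exist $T>0$ and a positive solution $u$ of \eqref{equ}, with bounded initial data, which blows up at time $T$ at the origin and nowhere else, and has the following properties.\\
(i) (Inner profile) As $s\to\infty$,
\[
w(y,s)=\kappa-e^{-s}h_2(y_1)h_2(y_2)+O(e^{-\frac32s})
\]
uniformly on compact sets and in $L^2_\rho(\R^2)$, where $\rho(y)=e^{-|y|^2/4}/(4\pi)$.\\
(ii) (Intermediate profile) As $s\to\infty$, $\sup_{y\in\R^2}|w(y,s)-\Phi(y,s)|\to0$, where
\[
\Phi(y,s)=\left[p-1+\frac{(p-1)^2}\kappa\left(e^{-s}y_1^2y_2^2+\delta e^{-2s}(y_1^6+y_2^6)\right)\right]^{-\frac1{p-1}}.
\]
(iii) (Final profile) As $t\to T$, $u(x,t)$ has a finite limit $u(x,T)$, uniformly on compact subsets of $\R^2\setminus\{0\}$, and
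\[
u(x,T)\sim\left[\frac{(p-1)^2}\kappa\left(x_1^2x_2^2+\delta(x_1^6+x_2^6)\right)\right]^{-\frac1{p-1}}\quad\mbox{as }x\to0.
\]
\end{thm}

\begin{nb}
The simplification comes from the unknown $v=u^{1-p}/(p-1)$. It solves a heat equation whose only nonlinear term, $|\nabla v|^2/v$, is a perturbation everywhere and up to the blow-up time. A single bound on the error in $v$ then gives (i), (ii), (iii) and the blow-up set. We use no spectral decomposition, degree argument or Liouville theorem. The only outside tools are the contraction principle, Duhamel's formula and interior regularity for the heat equation.
\end{nb}

\begin{nb}
Several ingredients have earlier sources. The profile is that of \cite{MZ}. The change of unknown is classical; see \cite{FKW} for a recent use with $p=2$. Its linearized version, together with polynomially weighted supremum norms, appears in \cite{BK,DNZ}. Refining an ODE solution with a prescribed blow-up time at each point is also the starting point of Cazenave, Han and Martel \cite{CHM} for a Schr\"odinger equation. Subtracting a Taylor polynomial from a potential, as in Lemma \ref{lemlin}, is a device from pointwise regularity theory; see Bers \cite{B} and, for parabolic equations, Han \cite{H}.
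\end{nb}

\subsection{Extension to other profiles and dimensions}

The proof uses very little about the cross, and it also gives the following.

\begin{thm}[General polynomial profiles]\label{th2}
Let $N\ge1$, $p>1$, and let $m\ge4$ be even. Let $G$ be a real polynomial such that $c|x|^{m+2}\le G(x)\le C|x|^m$ near $0$, for some $c,C>0$, and let $G_m$ be its homogeneous part of degree $m$. Then \eqref{equ} has a positive solution, with bounded initial data, which blows up at some time $T$ only at the origin and extends continuously to $\{t=T,\ x\neq0\}$. It satisfies
\[
u(x,t)\sim\kappa\,(T-t+G(x))^{-\frac1{p-1}}\quad\mbox{as }(x,t)\to(0,T),\ t\le T,
\]
and, for all $y$ and $s$,
\[
\left|w(y,s)-\kappa+\frac\kappa{p-1}e^{-(\frac m2-1)s}(e^{-\Delta}G_m)(y)\right|\le C'e^{-\frac{m-1}2s}(1+|y|)^{2m+6}.
\]
\end{thm}

Taking $G=\frac{p-1}\kappa B+|x|^{m+2}$ shows that every behavior \eqref{Am} occurs at an isolated blow-up point. Theorem \ref{th2} also covers the final profiles announced in Section 1.3 of \cite{MZ}.

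\medskip

The paper is organized as follows:\\
- Section \ref{secprof} gives the approximate solution;\\
- Section \ref{secerr} corrects it into an exact solution;\\
- Section \ref{secmain} derives Theorem \ref{th1};\\
- Section \ref{sectech} proves the linear estimate used in Section \ref{secerr}, and then Theorem \ref{th2}.

\section{Determination of the profile in the original variables}\label{secprof}

We use $\tau=T-t$ as the time variable and write
\[
L=\partial_t-\Delta=-\partial_\tau-\Delta,\qquad r=|x|+\sqrt\tau,\qquad
\Omega_T=(\R^N\times[0,T])\setminus\{(0,0)\}.
\]
The symbol $\nabla$ denotes the gradient in $x$. The positive constants $c$ and $C$ never depend on $T$. If $v>0$, a direct computation shows that
\begin{equation}\label{defv}
u(x,t)=\kappa\,v(x,T-t)^{-\frac1{p-1}}
\end{equation}
solves \eqref{equ} if and only if
\begin{equation}\label{eqv}
R(v):=Lv+1+\beta\frac{|\nabla v|^2}v=0,\qquad\mbox{where }\beta=\frac p{p-1}.
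\end{equation}
Our aim is a solution of \eqref{eqv} close to $\tau+G(x)$, where, for Theorem \ref{th1},
\begin{equation}\label{defG}
G(x)=\frac{p-1}\kappa\left(x_1^2x_2^2+\delta(x_1^6+x_2^6)\right).
\end{equation}
For $|x|\le1$ we have $|\nabla G|^2\le C(x_1^2x_2^2|x|^2+|x|^{10})$. Hence
\begin{equation}\label{hypG}
c|x|^6\le G\le C|x|^4\quad\mbox{and}\quad|\nabla G|^2\le C|x|^2G\quad\mbox{near }x=0.
\end{equation}
Nothing else about $G$ is used in this section.

\medskip

The first approximation is $H=\tau+e^{-\tau\Delta}G$, which satisfies $LH=-1$. Its remainder $\beta|\nabla H|^2/H$ is not quite small enough: it produces errors of order $r^6$, up to a logarithm, and $G$ is only of order $|x|^6$ on the axes. Since $L\log H=-1/H+|\nabla H|^2/H^2$, a multiple of $\log H$ can cancel the main part of this remainder. We therefore set
\[
P=e^{-\tau\Delta}|\nabla G|^2,\qquad S=\frac{|\nabla H|^2-P}\tau,\qquad
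Q=-\int_0^\tau e^{-(\tau-\sigma)\Delta}S(\cdot,\sigma)\,d\sigma.
\]
These are polynomials in $(x,\tau)$, because $|\nabla H|^2=P$ at $\tau=0$. They satisfy $LP=0$ and $LQ=S$. Near the origin, our profile is
\begin{equation}\label{defV0}
V_0=H+\beta\,(P\log H-Q).
\end{equation}
The properties that we need are collected in the next definition.

\begin{defi}[Approximate solutions]\label{defapp}
Let $k\ge2$ be an integer. An approximate solution of order $k$ is a smooth function $V$ on $\Omega_{T_0}$, for some $T_0\in(0,1]$, such that
\begin{equation}\label{app}
V\ge c\,(\tau+r^{k-1}+r^k),\qquad|\nabla V|\le C\tau^{-\frac38}V,\qquad|R(V)|\le C\tau^{-\frac78}r^k.
\end{equation}
\end{defi}

\begin{lem}[The profile]\label{lemV}
Let $G$ be a polynomial on $\R^N$ satisfying \eqref{hypG}, with quartic part $G_4$. There is an approximate solution $V$ of order $7$ such that
\begin{gather}
V=(\tau+G)(1+O(r))\quad\mbox{as }r\to0,\label{V1}\\
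|V-\tau-e^{-\tau\Delta}G_4|\le C(r^5+r^7)\quad\mbox{on }\Omega_{T_0}.\label{V2}
\end{gather}
\end{lem}

\begin{proof}
In Steps 1 and 2, $r>0$ is small and $\ell=|\log r|$.

\medskip

\textbf{Step 1: Size of the terms.}
Give the monomial $x^\alpha\tau^j$ the degree $|\alpha|+2j$. The operator $e^{-\tau\Delta}$ preserves this degree, and every monomial of $G$ has degree at least $4$. Counting degrees, we get
\begin{equation}\label{sizes}
\begin{gathered}
H-\tau=O(r^4),\quad\nabla H=O(r^3),\quad P=O(r^6),\quad S=O(r^4),\\
Q=O(\tau r^4),\quad|\nabla P|+|\nabla Q|=O(r^5).
\end{gathered}
\end{equation}
Separating the monomials which contain $\tau$, we also see that $H=\tau+G+O(\tau r^2)$, and that $|\nabla H|^2$ and $P$ are both equal to $|\nabla G|^2+O(\tau r^4)$. By \eqref{hypG},
\begin{equation}\label{H}
H=(\tau+G)(1+O(r^2)),\qquad H\ge c(\tau+r^6),\qquad|\nabla H|^2+|P|\le Cr^2H.
\end{equation}
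In particular $|\log H|\le C\ell$. From \eqref{defV0}, \eqref{sizes} and \eqref{H},
\begin{equation}\label{V0H}
|V_0-H|\le C\ell\min(r^2H,\,r^6),\qquad|\nabla(V_0-H)|\le C\ell r^5.
\end{equation}
Thus $V_0\ge H/2$, and $V_0$ satisfies \eqref{V1}, \eqref{V2} and the first bound in \eqref{app} for small $r$. Since $\sqrt H\ge cr^3$, we also have $|\nabla V_0|\le Cr\sqrt H$. The lower bound in \eqref{H} gives $H\ge c\tau^{3/4}r^{3/2}$, so that
\[
\frac{|\nabla V_0|}{V_0}\le\frac{Cr}{\sqrt H}\le C\tau^{-\frac38}.
\]

\textbf{Step 2: The remainder.}
Since $LP=0$ and $LH=-1$,
\[
L(P\log H)=-\frac PH+\frac{P|\nabla H|^2}{H^2}-\frac{2\nabla P\cdot\nabla H}H.
\]
Using $LQ=S$ and $P=|\nabla H|^2-\tau S$, we obtain
\[
\frac{R(V_0)}\beta=\left(\frac{|\nabla V_0|^2}{V_0}-\frac{|\nabla H|^2}H\right)-\frac{S\,(H-\tau)}H+\frac PH\,\frac{|\nabla H|^2}H-\frac{2\nabla P\cdot\nabla H}H.
\]
The last three terms are $O(r^8/H)$ by \eqref{sizes} and \eqref{H}. The first one equals
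\[
\frac{\nabla(V_0+H)\cdot\nabla(V_0-H)}{V_0}-\frac{|\nabla H|^2}{V_0}\,\frac{V_0-H}H,
\]
which is $O(\ell r^8/H)$ by \eqref{sizes} and \eqref{V0H}. Since $H\ge c\tau^{7/8}r^{3/4}$,
\[
|R(V_0)|\le C\tau^{-\frac78}r^7\cdot r^{\frac14}\ell\le C\tau^{-\frac78}r^7.
\]

\textbf{Step 3: Extension to the whole space.}
Fix $r_0\in(0,1)$ such that the above estimates hold for $r\le3r_0$, and set $T_0=r_0^2$. Take a smooth function $\chi(x)\in[0,1]$, equal to $1$ for $|x|\le r_0$ and supported in $\{|x|<2r_0\}$, and define
\[
V=\chi V_0+(1-\chi)|x|^7.
\]
For $|x|\le r_0$ we have $V=V_0$, and \eqref{app} and \eqref{V2} are already proved. On the compact set $\{r_0\le|x|\le2r_0,\ 0\le\tau\le T_0\}$ they hold because $V$ is smooth and positive there. For $|x|\ge2r_0$ they hold because $V=|x|^7$, $R(V)=1+O(|x|^5)$ and $r$ is comparable to $|x|$.
\end{proof}

\section{Control of the error}\label{secerr}

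Fix an integer $k\ge2$. For $T\in(0,1]$, let $X$ be the Banach space of continuous functions $f$ on $\R^N\times(0,T]$ such that
\[
\|f\|=\sup\ \tau^{\frac78}r^{-k}|f(x,\tau)|<\infty.
\]
The next lemma solves the linear heat equation with a solution that vanishes to order $k$ at the blow-up point.

\begin{lem}[A right inverse of the heat operator]\label{lemlin}
There is a linear map $f\mapsto z=\K f$, defined on $X$, with the following properties. The function $z$ is continuous on $\R^N\times[0,T]$, its gradient is continuous on $\R^N\times(0,T]$, $Lz=f$ in the sense of distributions, and
\begin{equation}\label{lin}
|z|\le CT^{\frac18}r^k\|f\|,\qquad|\nabla z|\le C\left(T^{\frac18}r^{k-1}+\tau^{-\frac38}r^k\right)\|f\|,
\end{equation}
where $C$ depends only on $N$ and $k$.
\end{lem}

\begin{proof}
See Section \ref{seclin}.
\end{proof}

\begin{prop}[From an approximate solution to an exact one]\label{propfix}
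Let $V$ be an approximate solution of order $k$. For small $T>0$, there is a continuous function $v$ on $\Omega_T$ which is a classical solution of \eqref{eqv} for $0<\tau<T$ and satisfies
\begin{equation}\label{vV}
v\ge\frac V2\quad\mbox{and}\quad|v-V|\le r^k\quad\mbox{on }\Omega_T.
\end{equation}
\end{prop}

\begin{proof}
By \eqref{app}, $\|R(V)\|\le M$ for some $M>0$ independent of $T\le T_0$. We look for $v=V+\K f$ with $\|f\|\le2M$. For such $f$, \eqref{lin} and the lower bound on $V$ give
\[
|\K f|\le CT^{\frac18}r^k\le CT^{\frac18}V,\qquad|\nabla\K f|\le C\tau^{-\frac38}V.
\]
Hence, for small $T$, \eqref{vV} holds and
\begin{equation}\label{drift}
|\nabla v|\le C\tau^{-\frac38}v.
\end{equation}
Equation \eqref{eqv} becomes
\[
f=\Psi(f):=-R(V)-\beta\left(\frac{|\nabla v|^2}v-\frac{|\nabla V|^2}V\right).
\]
Take $f_1$, $f_2$ in the ball $\{\|f\|\le2M\}$, and set $v_i=V+\K f_i$, $b_i=\nabla v_i/v_i$ and $z=v_1-v_2=\K(f_1-f_2)$. We have the identity
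\[
\frac{|\nabla v_1|^2}{v_1}-\frac{|\nabla v_2|^2}{v_2}=(b_1+b_2)\cdot\nabla z-(b_1\cdot b_2)\,z.
\]
Since $r\ge\sqrt\tau$ and $\tau\le T$, estimate \eqref{lin} implies
\[
|z|+\sqrt\tau\,|\nabla z|\le CT^{\frac18}r^k\|f_1-f_2\|.
\]
Together with \eqref{drift}, this yields
\[
|\Psi(f_1)-\Psi(f_2)|\le C\left(\tau^{-\frac38}|\nabla z|+\tau^{-\frac34}|z|\right)\le CT^{\frac18}\tau^{-\frac78}r^k\|f_1-f_2\|.
\]
For small $T$, the map $\Psi$ is therefore $\frac12$-Lipschitz on the ball. As $\|\Psi(0)\|=\|R(V)\|\le M$, it maps the ball into itself and has a fixed point.

The corresponding $v$ solves \eqref{eqv} in the sense of distributions. We now apply interior regularity for the heat equation (see \cite{LSU}) twice. Since $Lv$ is locally bounded for $0<\tau<T$, $v$ and $\nabla v$ are locally H\"older continuous. Then $Lv$ is locally H\"older continuous by \eqref{eqv}, so $v$ is a classical solution.
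\end{proof}

\section{Proof of the main result}\label{secmain}

\begin{proof}[Proof of Theorem \ref{th1}]
Let $G$ be given by \eqref{defG}, $V$ by Lemma \ref{lemV}, $v$ by Proposition \ref{propfix} with $k=7$, and $u$ by \eqref{defv}. By \eqref{vV} and \eqref{app},
\begin{equation}\label{low}
v\ge c(\tau+r^6)\quad\mbox{on }\Omega_T.
\end{equation}
Since $|v-V|\le r^7$, and $r^7\le Cr(\tau+G)$ for small $r$, the function $v$ inherits \eqref{V1} and \eqref{V2}:
\begin{gather}
v=(\tau+G)(1+O(r))\quad\mbox{as }r\to0,\label{v1}\\
\left|v-\tau-\frac{p-1}\kappa(x_1^2-2\tau)(x_2^2-2\tau)\right|\le C(r^5+r^7)\quad\mbox{on }\Omega_T.\label{v2}
\end{gather}
By \eqref{low}, $u$ is a positive solution of \eqref{equ} which is bounded on $\R^2\times[0,T']$ for every $T'<T$, and on $\{|x|\ge\epsilon\}\times[0,T)$ for every $\epsilon>0$. By \eqref{v1}, $u(0,t)\sim\kappa(T-t)^{-\frac1{p-1}}$. So $u$ blows up at time $T$, and only at the origin.

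In the variables \eqref{defw}, we have $\tau=e^{-s}$, $r=\sqrt\tau\,(1+|y|)$, and
\[
w=\kappa\left(\frac v\tau\right)^{-\frac1{p-1}},\qquad\Phi=\kappa\left(\frac{\tau+G}\tau\right)^{-\frac1{p-1}}.
\]

(i) Dividing \eqref{v2} by $\tau$, we get, for all $y\in\R^2$,
\[
\frac v\tau=1+\frac{p-1}\kappa\,\tau\,h_2(y_1)h_2(y_2)+O\left(\tau^{\frac32}(1+|y|)^7\right).
\]
By \eqref{low}, $v/\tau\ge c$. On $[c,\infty)$ we have $\xi^{-\frac1{p-1}}=1-\frac{\xi-1}{p-1}+O((\xi-1)^2)$. Therefore
\[
|w(y,s)-\kappa+e^{-s}h_2(y_1)h_2(y_2)|\le Ce^{-\frac32s}(1+|y|)^{14}\quad\mbox{for all }y\in\R^2.
\]
This gives the expansion both on compact sets and in $L^2_\rho$.

\smallskip

(ii) Let $\epsilon>0$ be small. Where $r\le\epsilon$, \eqref{v1} gives $|w-\Phi|\le C\epsilon\Phi\le C\kappa\epsilon$. Where $r\ge\epsilon$, both $v$ and $\tau+G$ are bounded below by a positive constant, so $w+\Phi\le C(\epsilon)\tau^{\frac1{p-1}}$. We conclude by letting $\tau\to0$ and then $\epsilon\to0$.

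\smallskip

(iii) The function $v$ is continuous and positive on $\Omega_T$. Hence $u(x,t)$ converges to $u(x,T)=[(p-1)v(x,0)]^{-\frac1{p-1}}$, uniformly on compact subsets of $\R^2\setminus\{0\}$. Finally, \eqref{v1} at $\tau=0$ reads $v(x,0)=G(x)(1+O(|x|))$, which is the stated equivalent.
\end{proof}

\section{Proof of the technical details}\label{sectech}

\subsection{The linear estimate}\label{seclin}

\begin{proof}[Proof of Lemma \ref{lemlin}]
We may assume that $\|f\|\le1$.

\medskip

\textbf{Step 1: Definition of $\K$.}
For $\sigma\in(0,T]$, set
\[
F_\sigma(\cdot,\tau)=e^{(\sigma-\tau)\Delta}f(\cdot,\sigma)\ \mbox{ if }0\le\tau<\sigma,\qquad F_\sigma(\cdot,\tau)=0\ \mbox{ if }\tau\ge\sigma,
\]
where $e^{\theta\Delta}$, $\theta>0$, is convolution with the heat kernel. We have $|f(x,\sigma)|\le\sigma^{-7/8}(|x|+\sqrt\sigma)^k$, and $\partial_\tau F_\sigma=-\Delta F_\sigma$ for $\tau<\sigma$. Differentiating the kernel therefore gives, for $0\le\tau<\sigma$ and $d=|\alpha|+2j$,
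\begin{equation}\label{ker}
|\partial_x^\alpha\partial_\tau^jF_\sigma(x,\tau)|\le C_d\,\sigma^{-\frac78}(\sigma-\tau)^{-\frac d2}(|x|+\sqrt\sigma)^k.
\end{equation}
Let $\Pi_\sigma$ be the Taylor polynomial
\[
\Pi_\sigma(x,\tau)=\sum_{|\alpha|+2j\le k-1}\partial_x^\alpha\partial_\tau^jF_\sigma(0,0)\,\frac{x^\alpha\tau^j}{\alpha!\,j!}.
\]
By \eqref{ker}, its coefficients of degree $d$ are $O(\sigma^{-7/8}\sigma^{(k-d)/2})$, hence integrable in $\sigma$. Moreover $L\Pi_\sigma=0$, because $LF_\sigma=0$ for $\tau<\sigma$ and $L$ lowers the degree by exactly two. We define
\[
z=\K f=\int_0^T(F_\sigma-\Pi_\sigma)\,d\sigma=\int_\tau^Te^{(\sigma-\tau)\Delta}f(\cdot,\sigma)\,d\sigma-\int_0^T\Pi_\sigma\,d\sigma.
\]
The last integral is a polynomial annihilated by $L$. The preceding one is Duhamel's formula with source $f$ and zero data at $t=0$. Thus $Lz=f$, and $z$ and $\nabla z$ are continuous for $\tau>0$. Continuity of $z$ up to $\tau=0$ follows from \eqref{ker} with $d=0$, by dominated convergence.

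\medskip

\textbf{Step 2: Proof of \eqref{lin}.}
We claim that
\begin{equation}\label{claim}
\begin{aligned}
|F_\sigma-\Pi_\sigma|&\le C\sigma^{-\frac78}r^k,\\
|\nabla(F_\sigma-\Pi_\sigma)|&\le C\sigma^{-\frac78}\left(r^{k-1}+\mathbf 1_{\{\sigma>\tau\}}(\sigma-\tau)^{-\frac12}r^k\right).
\end{aligned}
\end{equation}

\textit{Case 1: $\sqrt\sigma\le2r$.} We bound the two terms separately. The bound on the coefficients gives $|\Pi_\sigma|+r|\nabla\Pi_\sigma|\le C\sigma^{-7/8}r^k$. For $F_\sigma$ and $\nabla F_\sigma$, we use \eqref{ker} with $d=0$ and $d=1$, noting that $|x|+\sqrt\sigma\le3r$.

\textit{Case 2: $\sqrt\sigma>2r$.} Then $\tau<\sigma/4$ and $|x|<\sqrt\sigma/2$. We apply Taylor's formula to $\phi(\lambda)=F_\sigma(\lambda x,\lambda^2\tau)$ on $[0,1]$. The Taylor polynomial of $\phi$ of order $k-1$ at $0$ takes the value $\Pi_\sigma(x,\tau)$ at $\lambda=1$. The derivative $\phi^{(k)}(\lambda)$ is a linear combination of the terms
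\[
\lambda^{d-k}x^\alpha\tau^j\,(\partial_x^\alpha\partial_\tau^jF_\sigma)(\lambda x,\lambda^2\tau),\qquad k\le d=|\alpha|+2j\le2k.
\]
By \eqref{ker}, each of them is at most $C\sigma^{-7/8}r^d\sigma^{(k-d)/2}\le C\sigma^{-7/8}r^k$. The same argument for $\nabla F_\sigma$, with $k-1$ in place of $k$, gives $|\nabla(F_\sigma-\Pi_\sigma)|\le C\sigma^{-7/8}r^{k-1}$.

\smallskip

This proves \eqref{claim}. Integrating it in $\sigma$ gives \eqref{lin}, since
\[
\int_0^T\sigma^{-\frac78}d\sigma=8T^{\frac18}\quad\mbox{and}\quad\int_\tau^\infty\sigma^{-\frac78}(\sigma-\tau)^{-\frac12}d\sigma=C\tau^{-\frac38}.\qedhere
\]
\end{proof}

The proof of Theorem \ref{th1} is now complete.

\begin{nb}
At $t=0$, the function $v$ differs from the explicit profile $V$ by the polynomial $\int_0^T\Pi_\sigma\,d\sigma$. The coefficients of this polynomial play the role of the shooting parameters of \cite{MZ}. Here the fixed point selects them, as in the Lyapunov--Perron construction of stable manifolds.
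\end{nb}

\subsection{General polynomial profiles}

\begin{proof}[Proof of Theorem \ref{th2}]
Set $k=m+3$.

\medskip

\textbf{Step 1: A gradient bound.}
We use Glaeser's argument \cite{G}. Choose $A$ such that, for small $x\ne0$, we have $|\nabla G(x)|\le A|x|^{m-1}$, and $|D^2G|\le A|x|^{m-2}$ on the ball of center $x$ and radius $|x|$. The vector $h=-\nabla G(x)/(A|x|^{m-2})$ satisfies $|h|\le|x|$, so
\[
0\le G(x+h)\le G(x)-\frac{|\nabla G(x)|^2}{2A|x|^{m-2}}.
\]
Thus $|\nabla G|^2\le C|x|^{m-2}G$ near $0$.

\medskip

\textbf{Step 2: The profile.}
We need an approximate solution $V$ of order $k$ which satisfies \eqref{V1} and
\begin{equation}\label{Vm}
|V-\tau-e^{-\tau\Delta}G_m|\le C(r^{m+1}+r^k)\quad\mbox{on }\Omega_{T_0}.
\end{equation}
If $m=4$, then \eqref{hypG} holds and Lemma \ref{lemV} provides it. If $m\ge6$, no correction is needed and we take $V_0=H=\tau+e^{-\tau\Delta}G$. Indeed, counting degrees as before and using Step 1, we find for small $r$
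\[
H=(\tau+G)(1+O(r^{m-2})),\qquad H\ge c(\tau+r^{m+2}),\qquad|\nabla H|^2\le C\min(r^{m-2}H,\,r^{2m-2}).
\]
Since $m\ge6$, it follows that
\[
\frac{|\nabla H|^2}{H^2}\le C\tau^{-\frac34}r^{m-2-\frac{m+2}4}\le C\tau^{-\frac34},\qquad
R(H)=\beta\frac{|\nabla H|^2}H\le C\tau^{-\frac78}r^{2m-2-\frac{m+2}8}\le C\tau^{-\frac78}r^k.
\]
We then set $V=\chi H+(1-\chi)|x|^k$ and argue as in Step 3 of Lemma \ref{lemV}.

\medskip

\textbf{Step 3: Conclusion.}
Let $v$ be given by Proposition \ref{propfix} and $u$ by \eqref{defv}. Then $v$ is continuous on $\Omega_T$ and $v\ge c(\tau+r^{m+2})$. Since $r^k\le Cr(\tau+G)$ for small $r$, $v$ inherits \eqref{V1} and \eqref{Vm}. As in Section \ref{secmain}, this gives the blow-up set, the continuous extension and the equivalent of $u$. Dividing \eqref{Vm} for $v$ by $\tau$, we get
\[
\frac v\tau=1+\tau^{\frac m2-1}(e^{-\Delta}G_m)(y)+O\left(\tau^{\frac{m-1}2}(1+|y|)^k\right).
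\]
The expansion of $w$ follows from that of $\xi^{-\frac1{p-1}}$ on $[c,\infty)$, because the quadratic error is $O(\tau^{m-2}(1+|y|)^{2k})$ and $m-2\ge\frac{m-1}2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A} D. Amadori. Unstable blow-up patterns. \emph{Differential Integral Equations} 8 (1995), 1977--1996.

\bibitem{B} L. Bers. Local behavior of solutions of general linear elliptic equations. \emph{Comm. Pure Appl. Math.} 8 (1955), 473--496.

\bibitem{BK} J. Bricmont and A. Kupiainen. Universality in blow-up for nonlinear heat equations. \emph{Nonlinearity} 7 (1994), 539--575.

\bibitem{CHM} T. Cazenave, Z. Han and Y. Martel. Blowup on an arbitrary compact set for a Schr\"odinger equation with nonlinear source term. arXiv:1906.02983.

\bibitem{D} S. Duan. Flat standing sphere blow-up solutions for the nonlinear heat equation. arXiv:2510.17718.

\bibitem{DNZ} G. K. Duong, N. Nouaili and H. Zaag. Modulation theory for the flat blow-up solutions of nonlinear heat equation. arXiv:2206.04378.

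\bibitem{FKW} M. Fasondini, J. R. King and J. A. C. Weideman. Blow up in a periodic semilinear heat equation. \emph{Physica D} 446 (2023), 133660.

\bibitem{FK} S. Filippas and R. V. Kohn. Refined asymptotics for the blowup of $u_t-\Delta u=u^p$. \emph{Comm. Pure Appl. Math.} 45 (1992), 821--869.

\bibitem{FL} S. Filippas and W. Liu. On the blowup of multidimensional semilinear heat equations. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 10 (1993), 313--344.

\bibitem{GK85} Y. Giga and R. V. Kohn. Asymptotically self-similar blow-up of semilinear heat equations. \emph{Comm. Pure Appl. Math.} 38 (1985), 297--319.

\bibitem{GK89} Y. Giga and R. V. Kohn. Nondegeneracy of blowup for semilinear heat equations. \emph{Comm. Pure Appl. Math.} 42 (1989), 845--884.

\bibitem{G} G. Glaeser. Racine carr\'ee d'une fonction diff\'erentiable. \emph{Ann. Inst. Fourier} 13 (1963), 203--210.

\bibitem{H} Q. Han. On the Schauder estimates of solutions to parabolic equations. \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)} 27 (1998), 1--26.

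\bibitem{HV} M. A. Herrero and J. J. L. Vel\'azquez. Flat blow-up in one-dimensional semilinear heat equations. \emph{Differential Integral Equations} 5 (1992), 973--997.

\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'tseva. \emph{Linear and quasi-linear equations of parabolic type}. Amer. Math. Soc., 1968.

\bibitem{MZ97} F. Merle and H. Zaag. Stability of the blow-up profile for equations of the type $u_t=\Delta u+|u|^{p-1}u$. \emph{Duke Math. J.} 86 (1997), 143--195.

\bibitem{MZ} F. Merle and H. Zaag. On degenerate blow-up profiles for the subcritical semilinear heat equation. \emph{J. Eur. Math. Soc.} 28 (2026), 1081--1146. Statements are numbered as in arXiv:2205.06795.

\bibitem{V} J. J. L. Vel\'azquez. Classification of singularities for blowing up solutions in higher dimensions. \emph{Trans. Amer. Math. Soc.} 338 (1993), 441--464.

\end{thebibliography}

\end{document}
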